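\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Limit curves, Euler numbers and Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\renewcommand{\vec}[1]{\mathbf{#1}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\PSp}{\mathsf{PSp}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\wt}{\widetilde}
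\newcommand{\cmax}{c_{\max}}

\begin{document}

\begin{abstract}
We attach an Euler number to the limit curve of a projective Anosov representation of a closed genus $g$ surface group into $\SL(4,\bR)$. We prove that it is at most $3g-3$ in absolute value, that every integer in this range occurs, and that the bound is attained exactly by the Hitchin representations. The same method characterizes the $\Theta$-positive representations into $\SO_0(3,q)$, and the Hitchin representations into the split group $\G_2$, by the maximality of an Euler number.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed oriented surface $S$ of genus $g\ge 2$. A linear representation $\rho$ of $\Gamma$ is \emph{projective Anosov} if the ratio of the two largest singular values of $\rho(\gamma)$ grows exponentially with the word length of $\gamma$. It then preserves a closed curve $\Lambda$ in projective space, its \emph{limit curve}. The best known examples are the \emph{Hitchin representations}, which are the deformations of irreducible Fuchsian representations \cite{Hit,Lab}.

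The Euler number of a representation into $\PSL(2,\bR)$ satisfies the Milnor--Wood inequality \cite{Mil,Wood}, and Goldman \cite{Gol} proved that equality singles out Teichm\"uller space. The Toledo invariant plays the same role for Hermitian groups \cite{BIW}. The other higher Teichm\"uller spaces cannot be found in this way. The groups involved have finite fundamental group, and a Hitchin component in $\PSL(4,\bR)$ shares its characteristic class with a non-Hitchin component.

We show that in $\SL(4,\bR)$ the missing number is carried by the limit curve. Suppose that $\Lambda\subset\RP^3$ is non-contractible, so that its preimage $\widehat\Lambda$ in the $3$-sphere is an oriented circle. Choose a point outside $\widehat\Lambda$, and join it to its images under standard generators $a_i,b_i$ of $\Gamma$ by paths which avoid $\widehat\Lambda$. The relation $\prod[a_i,b_i]=1$ assembles translates of these paths into a loop. The \emph{Euler number} $e(\rho)$ is the linking number of this loop with $\widehat\Lambda$. If $\Lambda$ is contractible we set $e(\rho)=0$. We prove the analogue of the theorems of Milnor, Wood and Goldman for this number.

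\begin{thm}\label{thm:main}
The Euler number is locally constant on the space of projective Anosov representations $\rho:\Gamma\to\SL(4,\bR)$, and
\[|e(\rho)|\le 3g-3.\]
Equality holds if and only if $\rho$ is Hitchin. Every integer allowed by the inequality is attained.
\end{thm}

Thus a single singular value gap and the value of one topological invariant force the remaining gap, the convexity of the limit curve and total positivity. The intermediate values are also informative. The space of all representations of $\Gamma$ into $\PSL(4,\bR)$ has six connected components \cite{Hit}. For the Anosov locus the number of components is unbounded.

\begin{cor}\label{cor:components}
The space of projective Anosov representations of $\Gamma$ into $\PSL(4,\bR)$ has at least $6g-5$ connected components. At least $4g-6$ of them consist entirely of irreducible non-Hitchin representations.
\end{cor}

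There is a parallel invariant for the groups $\SO_0(3,q)$. For $q\ge5$ these are neither split nor Hermitian, and their $\Theta$-positive representations \cite{GWpos,GLW} form higher Teichm\"uller spaces of a third kind. The Euler number is now that of a plane bundle over $S$ determined by the convex hull of $\Lambda$ (Definition \ref{def:orth}).

\begin{thm}\label{thm:orth}
Let $q\ge3$. The Euler number is locally constant on the space of projective Anosov representations $\rho:\Gamma\to\SO_0(3,q)$, and
\[|e(\rho)|\le 4g-4.\]
Equality holds if and only if $\rho$ is $\Theta$-positive.
\end{thm}

This covers the other Anosov condition in $\SL(4,\bR)$, and an exceptional group.

\begin{cor}\label{cor:split}
Let $\rho:\Gamma\to\SL(4,\bR)$ be Anosov with respect to the stabilizer of a $2$-plane. Then $\rho$ is Hitchin if and only if $|e(\wedge^2\rho)|=4g-4$. A projective Anosov representation $\rho:\Gamma\to\G_2\subset\SO_0(3,4)$ is Hitchin if and only if $|e(\rho)|=4g-4$.
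\end{cor}

Our starting point is the work of Burelle and Kirk \cite{BK}. They identify positive tuples of $\PSp(4,\bR)$ flags with Legendrian polygons satisfying two conditions: transversality, and maximality of the Maslov index on triples of edges. In circle geometry these say that a curve is simple and has decreasing curvature. The limit curve of a projective Anosov representation is always transverse, but it need not have tangent lines, and there may be no invariant symplectic form. We find that the Maslov index survives the loss of both.

More precisely, we complete the points of $\Lambda$ to flags in all possible ways and define an index $c$ on triples of such flags. In the symplectic case $c$ is, up to sign, the Maslov index plus $\frac12$. Three planes in $\RP^3$ always meet, and this gives $|c|\le\frac32$. The Euler number is $2g-2$ times an average of $c$, which proves the inequality. In the case of equality almost every triple has maximal index, and an elementary lemma about plane curves turns this into a positive equivariant flag curve. The averaging, and the passage from a measurable to a monotone boundary map, follow the treatment of maximal representations in \cite{Ioz,BILW,BIW}. The transport between flags which defines $c$ is of the kind used in partial abelianization \cite{KR}.

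Topological invariants of Anosov representations were introduced by Guichard and Wienhard \cite{GWtop}. Theirs are characteristic classes on the unit tangent bundle of $S$, where an Euler number is visible only modulo $2g-2$. Stecker and Treib \cite{ST} distinguish components using orientations of the limit flags, and Kassel and Nolte \cite{KN} relate the characteristic class of $\rho$ to the homotopy class of the limit curve. Related results for $\G_2$, due to Davalo and Evans, are described in \cite{BDL}. The closest precedents for our equality statements concern maximal representations into $\Sp(4,\bR)$ and $\SO_0(2,3)$. Among these, the Hitchin representations are the Borel Anosov ones by Davalo \cite{Dav}, and they are the ones whose maximal surface has normal bundle of degree $4g-4$, see \cite{CTT}. The representations which realize the intermediate values in Theorem \ref{thm:main} were shown to be Anosov by Filip \cite{Fil}; see also \cite{Zha}. We make no claim about $\SL(n,\bR)$ for $n\ge5$, where two curves in projective space no longer link.

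Section \ref{sec:euler} defines the Euler numbers and computes them in examples. Section \ref{sec:index} expresses them through the index of a triple of flags and proves the two inequalities. Section \ref{sec:pos} treats the case of equality and deduces the corollaries.

\section{Notation}

We fix a hyperbolic metric on $S$, so that $\Gamma\subset\PSL(2,\bR)$ acts on $\bH^2$ and on the oriented circle $C=\partial\bH^2$. The visual measure on $C$ seen from $\zeta\in\bH^2$ is $\lambda_\zeta$. Once a point $x_\infty\in C$ is chosen, we write $x<x'$ if $(x_\infty,x,x')$ is positively oriented.

If $\V$ is a real vector space, $\Proj(\V)$ is its space of lines and $\bS(\V)$ its sphere of rays. For $r\in\bR$ we set
\[\iota(r)=\tfrac12(\lfloor r\rfloor+\lceil r\rceil).\]
This function is odd and satisfies $\iota(r+1)=\iota(r)+1$ and $|\iota(r)-r|<\frac12$. It fixes the integers and sends all other numbers into $\frac12+\bZ$.

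A projective Anosov representation $\rho$ on $\V$ has continuous equivariant \emph{limit maps}, which assign to $x\in C$ a line $p_x$ and a hyperplane $H_x\supset p_x$. They are \emph{transverse}, meaning that $p_x\not\subset H_{x'}$ for $x\ne x'$. At the attracting fixed point of $\gamma$, the line $p_x$ is the attracting line of $\rho(\gamma)$. The Anosov condition is open, and the limit maps depend continuously on $\rho$ \cite{GWdod}. We write
\[\Lambda=\{p_x ~|~ x\in C\},\qquad E_x=H_x/p_x.\]

We treat two situations side by side. In the \emph{linear case}, $\V=\bR^4$ and $\rho$ takes values in $\SL(4,\bR)$. In the \emph{orthogonal case}, $\V$ has a symmetric form $\langle\cdot,\cdot\rangle$ with $3$ positive and $q\ge3$ negative directions, and $\rho$ takes values in $\SO_0(3,q)$. Then $p_x$ is isotropic, $H_x=p_x^\perp$, and $E_x$ has signature $(2,q-1)$.

\section{Euler numbers of limit curves}\label{sec:euler}

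Let $\Gamma$ act on a path-connected space $X$, and let $\theta:X\to\bR/\bZ$ be a continuous map whose homotopy class is invariant. It defines a $\bZ$-cover $\wt X$, with deck generator $\tau$. The lifts to $\wt X$ of elements of $\Gamma$ which commute with $\tau$ form a central extension $\wt\Gamma$ of $\Gamma$ by $\bZ$. We define $\eu(X,\theta)\in\bZ$ by
\[\prod_{i=1}^g[\wt a_i,\wt b_i]=\tau^{\eu(X,\theta)}.\]
The standard generators are chosen so that $C$, with a map of degree one, gives $2g-2$. Equivalently, $\eu(X,\theta)$ is the degree of $\theta$ on a loop built from the relation as in the introduction.

This number is linear in the class of $\theta$ and is unchanged by pulling back under an equivariant map. Suppose that $X$ is the lift to $\bH^2$ of an oriented circle bundle over $S$ of Euler number $n$, and that $\theta$ has degree $k$ on the fibers. Then $|\eu(X,\theta)|=|kn|$.

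\subsection{The linear case}

Suppose that $\Lambda$ is non-contractible. Its preimage $\widehat\Lambda\subset\bS(\V)$ is an embedded circle, oriented by $C$. By Alexander duality, $X=\bS(\V)\setminus\widehat\Lambda$ is connected and linking with $\widehat\Lambda$ generates $H^1(X;\bZ)$. This class is invariant, because $\Gamma$ preserves the orientations of $\bS(\V)$ and $\widehat\Lambda$. Let $\theta$ represent it.

\begin{defn}
The \emph{Euler number} of $\rho$ is $e(\rho)=\eu(X,\theta)$ if $\Lambda$ is non-contractible, and $0$ otherwise.
\end{defn}

\begin{lem}\label{lem:cross}
Suppose that $\Lambda$ is non-contractible. Let $x\neq x'$, and let $\alpha,\alpha'$ be linear forms with kernels $H_x,H_{x'}$. Then the function $\alpha/\alpha'$ on $\Lambda\setminus\{p_{x'}\}$ changes sign at $p_x$, and the circle $\bS(H_x\cap H_{x'})$ has linking number $\pm1$ with $\widehat\Lambda$.
\begin{proof}
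The function vanishes only at $p_x$. If it does not change sign, we may assume that it is nonnegative. Then $\alpha+\alpha'$ does not vanish on $\Lambda$, so $\Lambda$ lies in an affine chart, which is a contradiction. The circle bounds a hemisphere of $\bS(H_x)$. This hemisphere meets $\widehat\Lambda$ in one interior point, where $\widehat\Lambda$ passes from one side of it to the other.
\end{proof}
\end{lem}

All our examples are computed with the next lemma.

\begin{lem}\label{lem:split}
Suppose that $\Lambda$ is non-contractible. Let $\V=P_\zeta\oplus Q_\zeta$, $\zeta\in\bH^2$, be a continuous equivariant splitting into oriented planes, such that no $Q_\zeta$ contains a line $p_x$. Let $n_P,n_Q$ be the Euler numbers of the two plane bundles over $S$, and let $k$ be the degree of the projection $\widehat\Lambda\to\bS(P_\zeta)$. Then
\[|n_P|=|k|(g-1),\qquad |e(\rho)|=|k\,n_Q|.\]
\begin{proof}
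Since $\widehat\Lambda$ double covers $C$, its Euler number for a map of degree one is $g-1$. The equivariant projection $\bH^2\times\widehat\Lambda\to\bS(P)$ then gives the first formula. The circles $\bS(Q_\zeta)$ link $\widehat\Lambda$ exactly $\pm k$ times, so the equivariant map $\bS(Q)\to X$ gives the second.
\end{proof}
\end{lem}

\begin{prop}\label{prop:values}
Irreducible Fuchsian representations have $|e|=3g-3$. Every integer of absolute value at most $3g-3$ is the Euler number of a projective Anosov representation with non-contractible limit curve.
\begin{proof}
Let $\rho_0:\Gamma\to\SL(2,\bR)$ lift the inclusion. The limit curve of $\mathrm{Sym}^3\rho_0$ consists of the cubes of vectors. Let $P_\zeta$ and $Q_\zeta$ be the planes on which the rotations about $\zeta$ act with weights $1$ and $3$. A cube has a nonzero component in each, and $|n_P|=g-1$, $|n_Q|=3g-3$. Lemma \ref{lem:split} gives $|e|=3g-3$. It also gives $e=0$ for the sum of $\rho_0$ and a trivial representation.

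Conjugation by a matrix of negative determinant changes the sign of $e$. So it remains to realize $|e|=n$ for $1\le n\le3g-3$. Let $K$ be the canonical bundle of $S$, let $B$ be an effective divisor of degree $3g-3-n$, and put $L=K^{3/2}(-B)$. The chain of natural $K$-twisted maps
\[L\longrightarrow K^{1/2}\longrightarrow K^{-1/2}\longrightarrow L^{-1}\]
is a stable Higgs bundle, since its proper invariant sums of summands have degrees $-n$, $-n-g+1$ and $-n$. It defines a real polarized variation of Hodge structure with Hodge numbers $(1,1,1,1)$ and monodromy $\rho:\Gamma\to\Sp(4,\bR)$ (see \cite[Section 4.3]{CTT} and \cite{Zha}). Here $\deg\mathcal V^{3,0}=n$, $\deg\mathcal V^{2,1}=g-1$, and the middle map is an isomorphism.

We use two results of Filip \cite{Fil} on such variations, his Anosov theorem and his uniformization of real Lagrangians. First, $\rho$ is projective Anosov. Second, if the complexification of a real Lagrangian meets $\mathcal V^{3,0}_\zeta\oplus\mathcal V^{2,1}_\zeta$ nontrivially for some $\zeta$, then this Lagrangian lies in the domain of discontinuity, that is, it contains no $p_x$.

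The curve $\Lambda$ is non-contractible. Otherwise the symplectic form, evaluated on a closed lift, would be an antisymmetric function without zeros on the connected set of pairs of distinct points of $C$.

Suppose that a nonzero real vector $\vec v$ has components $\vec v^{3,0}$ and $\vec v^{2,1}$ of equal Hodge norm. Then the real and imaginary parts of $\vec v^{3,0}+\vec v^{2,1}$ span a Lagrangian of the above type which contains $\vec v$. Hence $|\vec v^{3,0}|-|\vec v^{2,1}|$ has constant nonzero sign on $\bH^2\times\widehat\Lambda$. Lemma \ref{lem:split} therefore applies to the real planes underlying $\mathcal V^{2,1}$ and $\mathcal V^{3,0}$, in one of the two possible orders. In either order it gives $|e(\rho)|=|n_Pn_Q|/(g-1)=n$.
\end{proof}
\end{prop}

\subsection{The orthogonal case}

We call $\rho$ \emph{spacelike} if there are generators $\vec p_x\in p_x$, continuous in $x$, such that
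\[\langle\vec p_x,\vec p_{x'}\rangle>0\ \text{ for }x\ne x',\qquad \rho(\gamma)\vec p_x\in\bR_{>0}\,\vec p_{\gamma x}.\]
When $q=3$ we allow the form to be replaced by its opposite first. At most one of the two signs can work, as one sees from the product of the three pairings in a triple.

For spacelike $\rho$, let $\Omega$ be the convex cone of positive combinations of the $\vec p_x$. Its elements are nonzero and have nonnegative norm. Put
\[X=\{(\vec o,\vec n) ~|~ \vec o\in\Omega,\ \vec n\in\vec o^\perp\setminus\bR\vec o,\ \langle\vec n,\vec n\rangle\ge0\}.\]
Let $\V_+$ be an oriented positive definite $3$-plane. The fibers of $X\to\Omega$ are path-connected, and each meets the bundle of unit circles of the planes $\V_+\cap\vec o^\perp$. So $X$ is path-connected.

The orthogonal projection $\mathrm{pr}:\V\to\V_+$ is injective on nonnegative subspaces. Hence $\vec n$ has nonzero image in the oriented plane $\V_+/\bR\,\mathrm{pr}(\vec o)$. These planes form a trivial bundle over the convex set $\Omega$, and we let $\theta(\vec o,\vec n)$ be the angle of this image in a trivialization. The positive $3$-planes form a contractible space, and $\SO_0(3,q)$ preserves their orientation. So the homotopy class of $\theta$ is invariant.

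\begin{defn}\label{def:orth}
The \emph{Euler number} of $\rho$ is $e(\rho)=\eu(X,\theta)$ if $\rho$ is spacelike, and $0$ otherwise.
\end{defn}

Choose a continuous equivariant family of positive $3$-planes $\V_+(\zeta)$. Let $|\cdot|_\zeta$ be the associated Euclidean norms, and put
\begin{equation}\label{eq:normal}
\vec o(\zeta)=\int_C\frac{\vec p_x}{|\vec p_x|_\zeta}\,d\lambda_\zeta(x)\in\Omega,\qquad \mathcal N_\zeta=\V_+(\zeta)\cap\vec o(\zeta)^\perp.
\end{equation}
The unit circle bundle of $\mathcal N$ maps equivariantly to $X$, and $\theta$ has degree $\pm1$ on its fibers. So $e(\rho)$ is, up to sign, the Euler number of $\mathcal N$. Replacing every $\vec p_x$ by $-\vec p_x$ reverses the orientation of $\mathcal N$. We remove this ambiguity by choosing the generators so that $e(\rho)\ge0$.

\begin{prop}\label{prop:const}
In both cases, $e$ is locally constant on projective Anosov representations.
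\begin{proof}
Since the limit maps vary continuously, being non-contractible and being spacelike are open and closed conditions. In the linear case, the loop built from the relation can be deformed with $\rho$. For nearby representations it stays disjoint from the moving curve $\widehat\Lambda$, so the linking number does not change. In the orthogonal case, the bundle $\mathcal N$ can locally be chosen to vary continuously with $\rho$.
\end{proof}
\end{prop}

From now on $\Lambda$ is non-contractible in the linear case and $\rho$ is spacelike in the orthogonal case, unless we say otherwise.

\section{Euler numbers and triples of flags}\label{sec:index}

Let $Y$ be the space of pairs $y=(x,l)$, where $x\in C$ and $l$ is a line in $E_x$, required to be isotropic in the orthogonal case. We call $x$ the \emph{base point} of $y$. We identify $y$ with the flag formed by $p_x$, the plane lying over $l$, and $H_x$. The space $Y$ is a compact fiber bundle over $C$ on which $\Gamma$ acts.

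\subsection{Transport}

Define $Z_x\subset X$ to be $\bS(H_x)\setminus\bS(p_x)$ in the linear case, and $\{(\vec o,\vec n)\in X ~|~ \vec o\in p_x\}$ in the orthogonal case. Reduction modulo $p_x$ maps $Z_x$, with contractible fibers, onto a set $N_x$ of rays of $E_x$. This set consists of all rays in the linear case and of the nonnegative rays in the orthogonal case.

In both cases $N_x$ retracts onto a circle, on which $\theta$ has degree $\pm1$. In the linear case this is Lemma \ref{lem:cross}. In the orthogonal case the circle lies in a positive plane $\Pi\subset p_x^\perp$, and $\mathrm{pr}$ maps $p_x\oplus\Pi$ isomorphically onto $\V_+$. So $\wt X$ induces universal covers $\wt N_x\to N_x$, which vary continuously with $x$ and are permuted by $\wt\Gamma$. Let $\sigma$ be the unique lift of $-I$ to $\wt N_x$ with $\sigma^2=\tau$.

Let $\wt Y_x$ be all of $\wt N_x$ in the linear case, and its part over the isotropic rays in the orthogonal case. The union $\wt Y$ of these sets is a connected $\bZ$-cover of $Y$ with deck generator $\sigma$. Since $\tau=\sigma^2$, the Euler number of this cover is
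\begin{equation}\label{eq:double}
\eu(Y)=2e(\rho).
\end{equation}
In particular, in the linear case $e(\rho)$ depends only on the action of $\rho$ on $\Proj(\V)$.

For $x\ne x'$, transversality shows that $H_x\cap H_{x'}$ projects isomorphically to both $E_x$ and $E_{x'}$. This gives an isomorphism $\varphi_{xx'}:E_{x'}\to E_x$, which is an isometry in the orthogonal case. It has a canonical lift $\wt\varphi_{xx'}:\wt N_{x'}\to\wt N_x$. In the linear case, both covers are identified with the preimage of $\bS(H_x\cap H_{x'})$ in $\wt X$. In the orthogonal case, we fix $\vec n\in H_x\cap H_{x'}$ and lift the path $(\vec o,\vec n)$ in which $\vec o$ runs along the segment from $\vec p_{x'}$ to $\vec p_x$. These lifts are $\wt\Gamma$-equivariant and commute with $\tau$, hence with $\sigma$. They satisfy $\wt\varphi_{x'x}=\wt\varphi_{xx'}^{-1}$.

The transport is not flat. Both inequalities come from the following restriction on its holonomy.

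\begin{lem}\label{lem:hol}
Let $x_1,x_2,x_3\in C$ be distinct. The holonomy $\wt h=\wt\varphi_{x_1x_2}\wt\varphi_{x_2x_3}\wt\varphi_{x_3x_1}$ has a fixed point in $\wt N_{x_1}$. In the orthogonal case, the underlying isometry $h$ of $E_{x_1}$ fixes a positive plane pointwise.
\begin{proof}
Let $W=H_{x_1}\cap H_{x_2}\cap H_{x_3}$. The map $h$ fixes the image of $W$ pointwise. In the linear case $W\neq0$. A point of $\wt X$ above a ray of $W$ defines points of the three covers $\wt N_{x_i}$, and these correspond under all three transports.

In the orthogonal case, the Gram matrix of the $\vec p_{x_i}$ has zero diagonal and positive entries elsewhere, so it has signature $(1,2)$. Hence $W$ has signature $(2,q-2)$. Take a positive vector $\vec n\in W$. The three paths which define the transports form a loop in $X$. It bounds the set of pairs $(\vec o,\vec n)$ with $\vec o$ in the triangle spanned by the $\vec p_{x_i}$, so its lift is closed.
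\end{proof}
\end{lem}

\subsection{The index}

We first define the classical relative index $j$ of two points in one fiber $\wt Y_x$.

In the linear case, choose a basis of $E_x$ and let $\pi t$ be the lifted polar angle. We orient the basis so that $\sigma$ is $t\mapsto t+1$, and set
\[j(t,t')=\iota(t'-t).\]
This depends only on the order of $\wt Y_x$ and on $\sigma$, and not on the basis.

In the orthogonal case, choose a positive plane $\Pi\subset E_x$. An isotropic ray is spanned by the sum of a unit vector of $\Pi$, with angle $t$, and a unit vector $\vartheta$ of $\Pi^\perp$. So $\wt Y_x=\bR\times S^{q-2}$, and we orient $\Pi$ so that $\sigma(t,\vartheta)=(t+\pi,-\vartheta)$. Let $\delta\in[0,\pi]$ be the spherical distance from $\vartheta$ to $\vartheta'$. We set
\[j\big((t,\vartheta),(t',\vartheta')\big)=\iota(r_+)+\iota(r_-),\qquad r_\pm=\frac{t'-t\pm\delta}{2\pi}.\]
The product of the two isotropic vectors is $-2\sin(\pi r_+)\sin(\pi r_-)$. Hence the number of integers among $r_\pm$ is $0$ if the two lines are not orthogonal, $1$ if they are orthogonal and distinct, and $2$ if they coincide. This number does not depend on $\Pi$, so by continuity neither does $j$.

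In both cases $j$ is antisymmetric, and applying $\sigma$ to its second argument adds $1$. For points of $\wt Y$ with distinct base points $x,x'$, put
\[d(\wt y,\wt y')=j(\wt y,\wt\varphi_{xx'}\wt y').\]
The Borel function $d$ has the same two properties and is invariant under $\wt\Gamma$.

\begin{defn}
The \emph{index} of three flags $y_1,y_2,y_3\in Y$ with distinct base points is
\[c(y_1,y_2,y_3)=d(\wt y_1,\wt y_2)+d(\wt y_2,\wt y_3)+d(\wt y_3,\wt y_1).\]
\end{defn}

The index is independent of the lifts and is an alternating $\Gamma$-invariant cocycle. If $\wt l_i$ denotes the transport of $\wt y_i$ to the fiber over $x_1$, then
\begin{equation}\label{eq:c}
c(y_1,y_2,y_3)=j(\wt l_1,\wt l_2)+j(\wt l_2,\wt h\,\wt l_3)+j(\wt l_3,\wt l_1).
\end{equation}
Put $\cmax=\frac32$ in the linear case and $\cmax=2$ in the orthogonal case.

\begin{prop}\label{prop:bound}
We have $|c|\le\cmax$. If equality holds, then the three flags are pairwise transverse.
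\begin{proof}
Formula \eqref{eq:c} writes $c$ as a sum $\sum\iota(r_i)$ of three terms in the linear case and of six terms in the orthogonal case. Let $n$ be the number of $r_i$ which are not integers, so that $c\in\frac n2+\bZ$. The flags are pairwise transverse exactly when no $r_i$ is an integer.

In the linear case, $\wt h$ is increasing, commutes with $t\mapsto t+1$ and has a fixed point. Therefore
\begin{equation}\label{eq:disp}
|\wt h(t)-t|<1\quad\text{for all }t.
\end{equation}
It follows that $|\sum r_i|<1$ and $|c|<\frac n2+1$. So $|c|\le\frac n2\le\frac32$.

In the orthogonal case, take for $\Pi$ the plane fixed by $h$. Then $h$ preserves the projection to $\Pi$, so $\wt h$ changes its lifted angle $t$ by a constant on $\wt N_{x_1}$. The constant is zero by Lemma \ref{lem:hol}. Hence $\sum r_i=0$. If $n=0$ then $c=0$. Otherwise $|c|<\frac n2$, so $|c|\le\frac n2-1\le2$.
\end{proof}
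\end{prop}

\subsection{The integral formula}

The action of $\Gamma$ on $C$, with the Lebesgue measure class, is amenable \cite[4.3.1 and 4.3.7]{Zim}. So there is a measurable family of probability measures $\mu_x$ on the fibers $Y_x$ such that $\gamma_*\mu_x=\mu_{\gamma x}$ almost everywhere. These measures replace the tangent lines which $\Lambda$ may lack. Put
\[\bar c(x_1,x_2,x_3)=\int c\;d\mu_{x_1}d\mu_{x_2}d\mu_{x_3},\qquad \nu_\zeta=\int_C\mu_x\,d\lambda_\zeta(x).\]
The measures $\nu_\zeta$ on $Y$ are mutually equivalent, and $\gamma_*\nu_\zeta=\nu_{\gamma\zeta}$. Let $T\cong\Gamma\backslash\PSL(2,\bR)$ be the space of positively oriented triples in $C$ modulo $\Gamma$, with its Haar probability measure.

\begin{prop}\label{prop:integral}
We have $e(\rho)=(2g-2)\int_T\bar c$.
\begin{proof}
Continuous $\Gamma$-invariant functions on the powers of $\bH^2$ compute $H^*(\Gamma;\bR)$. In this complex, consider the cocycle
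\[\kappa(\zeta_1,\zeta_2,\zeta_3)=\int c\;d\nu_{\zeta_1}d\nu_{\zeta_2}d\nu_{\zeta_3}=\int\bar c\;d\lambda_{\zeta_1}d\lambda_{\zeta_2}d\lambda_{\zeta_3}.\]

We first identify its class. Fix $\zeta$, and fix $\wt y_0\in\wt Y$ whose base point has trivial stabilizer. Almost every $y$ has a unique lift with $d(\wt y_0,\wt y)\in[0,1)$, and this lifts $\nu_\zeta$ to a measure $\wt\nu$ on $\wt Y$. For a lift $\wt\gamma$ of $\gamma\in\Gamma$ to $\wt Y$, put
\[f(\wt\gamma)=\iint d(\wt y,\wt\gamma\wt y')\,d\wt\nu(\wt y)\,d\wt\nu(\wt y').\]
The integrand is bounded. Indeed, $c$ is bounded, so $d$ is additive up to a bounded error along the chain $\wt y,\wt y_0,\wt\gamma\wt y_0,\wt\gamma\wt y'$ (omit the third point if $\gamma=1$). We have $f(\sigma\wt\gamma)=f(\wt\gamma)+1$ and
\[\kappa(\zeta,\gamma_1\zeta,\gamma_1\gamma_2\zeta)=f(\wt\gamma_1)+f(\wt\gamma_2)-f(\wt\gamma_1\wt\gamma_2).\]
So, up to a universal sign, $\kappa$ represents the real class of the central extension defined by $\wt Y$.

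The same argument applies to $C=\bR/\bZ$ with $d(t,t')=\iota(t'-t)$. The index of a triple is then $\pm\frac12$ according to its orientation. Call the resulting cocycle $\kappa_0$. Its class spans $H^2(\Gamma;\bR)$, and
\[\kappa=\frac{\eu(Y)}{2g-2}\,\kappa_0+\text{a coboundary}.\]

Now average this identity over $\Gamma\backslash\PSL(2,\bR)$. Averaging fixes $\kappa_0$ and sends coboundaries to coboundaries. The average of $\bar c$ equals $\pm\int_T\bar c$ according to the orientation of the triple, so the average of $\kappa$ is $2(\int_T\bar c)\,\kappa_0$. Therefore $\eu(Y)=(4g-4)\int_T\bar c$, and \eqref{eq:double} finishes the proof.
\end{proof}
\end{prop}

Together with Proposition \ref{prop:bound}, this gives both inequalities.

\begin{cor}\label{cor:MW}
We have $|e(\rho)|\le(2g-2)\,\cmax$. If equality holds then, after replacing $\theta$ by $-\theta$ if necessary, $c=\cmax$ on $\nu_\zeta^{\otimes3}$-almost every triple with positively oriented base points.
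\end{cor}

\subsection{In coordinates}\label{sec:coord}

Fix $y_\infty=(x_\infty,l_\infty)\in Y$. We describe a chart in which each flag $y$ transverse to $y_\infty$ is written uniquely as $u(y)F_0$. Here $F_0$ is a reference flag, and $u(y)$ lies in the unipotent radical $U$ of the stabilizer of $y_\infty$.

\subsubsection*{The linear case}
Choose a basis in which $y_\infty$ is $\langle\vec e_4\rangle\subset\langle\vec e_3,\vec e_4\rangle\subset\langle\vec e_2,\vec e_3,\vec e_4\rangle$. Let $F_0$ be the standard flag. The elements of $U$ are
\[u=\begin{pmatrix}1&0&0&0\\a&1&0&0\\b&m&1&0\\z&\beta_1&\beta_2&1\end{pmatrix}.\]
We identify $E_{x_\infty}$ with $\bR^2$ using $\vec e_2,\vec e_3$, and choose the sign of $\vec e_3$ so that $\sigma$ increases the polar angle. Put $\vec v=(a,b)$. Let $\beta$ be the linear form on $\bR^2$ with $\beta(1,m)=\beta_1$ and $\beta(0,1)=\beta_2$. The hyperplane of $uF_0$ is the kernel of
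\[\alpha(X_1,\eta,X_4)=X_4-zX_1-\beta(\eta-X_1\vec v),\qquad\eta\in\bR^2.\]

Let $y,y'$ have base points $x<x'$. The entry $z$ of $u(y)^{-1}u(y')$ depends only on $x,x'$. It is continuous and never zero, and we choose the sign of $\vec e_4$ to make it positive. Thus the function $\alpha/X_1$ associated with any base point is positive on the part of $\Lambda$ after that point. By Lemma \ref{lem:cross} it is negative on the part before.

Now let $y=F_0$ and $y'=uF_0$, with $x<x'$. Evaluating the form $\alpha$ of $y'$ at $\vec e_1$ gives
\begin{equation}\label{eq:signs}
z>0,\qquad z-\beta(\vec v)>0.
\end{equation}
The transport takes $\eta\in\bR^2$ to the class of $(0,\eta,\beta(\eta))$ in $E_{x'}$. In particular, the line of $y'$ corresponds to the slope $m$. To bring this vector into $H_x$ we subtract $\beta(\eta)/z$ times $(1,\vec v,z)$. So the holonomy of $(x_\infty,x,x')$ is
\begin{equation}\label{eq:h}
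h(\eta)=\eta-\frac{\beta(\eta)}{z}\,\vec v.
\end{equation}
We put $\varepsilon=\mathrm{diag}(1,-1,-1,1)$.

\subsubsection*{The orthogonal case}
Write $\V=\bR\vec e_0\oplus E\oplus\bR\vec e_\infty$ and $E=\bR\vec f_0\oplus M\oplus\bR\vec f_\infty$. Here $(\vec e_0,\vec e_\infty)$ and $(\vec f_0,\vec f_\infty)$ are pairs of isotropic vectors with product $1$, orthogonal to $E$ and $M$ respectively. We require $\vec e_\infty=\vec p_{x_\infty}$ and $l_\infty=\bR\vec f_\infty$. The space $M$ has signature $(1,q-2)$. The flag $F_0$ is $\langle\vec e_0\rangle\subset\langle\vec e_0,\vec f_0\rangle$. For $\vec m\in M$ put
\[\ell_{\vec m}=\vec f_0+\vec m-\tfrac12\langle\vec m,\vec m\rangle\vec f_\infty.\]

The elements of $U$ are the products $n(\vec w)k(\vec m)$ with $\vec w\in E$ and $\vec m\in M$. The map $n(\vec w)$ fixes $\vec e_\infty$, acts trivially on $E_{x_\infty}=E$, and sends $\vec e_0$ to $\vec e_0+\vec w-\frac12\langle\vec w,\vec w\rangle\vec e_\infty$. The map $k(\vec m)$ fixes $\vec e_0$ and $\vec e_\infty$, and sends $\ell_{\vec m'}$ to $\ell_{\vec m+\vec m'}$.

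Let $y=F_0$ and $y'=n(\vec w)k(\vec m)F_0$ be points of $Y$ with distinct base points $x,x'$. Then $\langle\vec w,\vec w\rangle<0$, because $\rho$ is spacelike. The transport takes $\eta\in E$ to the class of $\eta-\langle\eta,\vec w\rangle\vec e_\infty$ in $E_{x'}$, so the line of $y'$ corresponds to $\bR\ell_{\vec m}$. Subtracting a multiple of $n(\vec w)\vec e_0$ to bring this vector into $H_x$, we find that the holonomy is the reflection
\[h(\eta)=\eta-2\frac{\langle\eta,\vec w\rangle}{\langle\vec w,\vec w\rangle}\vec w.\]

The fiber $\wt Y_{x_\infty}=\bR\times S^{q-2}$ is the Einstein cylinder. Write $\ll$ for its chronological order, defined by $t'-t>\delta$. Fix a lift $\wt l_\infty$. The points with $|t'-t|<\delta$ relative to $\wt l_\infty$ form the \emph{Minkowski patch}. It contains exactly one lift $\wt l_{\vec m}$ of each line $\bR\ell_{\vec m}$, and $j(\wt l_\infty,\wt l_{\vec m})=0$. We have $\wt l_{\vec m}\ll\wt l_{\vec m'}$ if and only if $\vec m'-\vec m\in M^+$, where $M^+$ is one of the two open cones of positive vectors in $M$.

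We will use three elementary properties. They follow from the triangle inequality and from the fact that spherical triangles have perimeter at most $2\pi$.
\begin{itemize}
\item Two points over non-orthogonal lines with $j=1$ are related by $\ll$.
\item Within the patch we have $|j|\le1$, and $\ll$ implies $j=1$.
\item A point which lies between two points of the patch for $\ll$ belongs to the patch.
\end{itemize}

Finally, fix a linear form $\psi$ on $M$ which is positive on $\overline{M^+}\setminus\{0\}$. Let $a$ be the coefficient of $\vec f_0$ in $\vec w$, let $b$ be the value of $\psi$ on the $M$-component of $\vec w$, and let $m=\psi(\vec m)$. Let $\varepsilon$ act by $-I$ on $E$ and fix $\vec e_0,\vec e_\infty$.

\subsubsection*{Both cases}
Our normalizations are preserved if we change the chart by $\varepsilon$ or by an element of $U$. Conjugation by $\varepsilon$ changes the signs of $a$ and $b$ and fixes $m$. The three coordinates multiply by the rule
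\begin{equation}\label{eq:law}
(a,b,m)\cdot(a',b',m')=(a+a',\ b+ma'+b',\ m+m').
\end{equation}
We write $a(y),b(y),m(y)$ for the coordinates of $u(y)$.

\section{Positivity}\label{sec:pos}

\subsection{Flag positivity}

In the linear case, let $U^{>0}$ be the set of elements of $U$ whose minors are all positive, apart from those which vanish by triangularity. It is enough to check the minors with consecutive rows and initial columns \cite[Theorem 2.8]{Pin}. The nonconstant ones are
\begin{equation}\label{eq:minors}
a,\quad b,\quad z,\quad am-b,\quad b\beta_1-mz,\quad z-\beta(\vec v).
\end{equation}
In the orthogonal case, following \cite{GWpos}, let $U^{>0}$ be the set of products
\begin{equation}\label{eq:semigroup}
n(s\vec f_0)\,k(\vec v)\,n(s'\vec f_0)\,k(\vec v')=n(s\ell_{0}+s'\ell_{\vec v})\,k(\vec v+\vec v')
\end{equation}
with $s,s'>0$ and $\vec v,\vec v'\in M^+$. For $q=3$ this is Lusztig's semigroup \cite{Lus}.

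In both cases $U^{>0}$ is an open subsemigroup of $U$. It is therefore stable under multiplication on either side by elements of its closure. A tuple of flags is \emph{positive} if, for some choice of basis, it is a subtuple of a tuple
\[(y_\infty,u_1F_0,\dots,u_kF_0)\quad\text{with }u_i^{-1}u_{i+1}\in U^{>0}.\]
A map from $C$ to flags is \emph{positive} if it sends cyclically ordered tuples to positive tuples. We rely on the following results.
\begin{enumerate}
\item[(P1)] Hitchin representations are Borel Anosov \cite{Lab}. A representation into $\SL(4,\bR)$ is Hitchin if it admits a continuous equivariant map $C\to\RP^3$ which sends any four distinct points to independent lines \cite[Th\'eor\`eme 1]{Gui}.
\item[(P2)] The four lines of a positive quadruple of flags in $\bR^4$ are independent. A representation into a split adjoint group is Hitchin if and only if it admits a continuous equivariant map from $C$ to the full flag manifold which is positive in Lusztig's sense \cite{FG}.
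\item[(P3)] A representation into $\SO_0(3,q)$ which admits a positive equivariant map on $C$ is \emph{$\Theta$-positive}; the definition does not require continuity. A $\Theta$-positive representation is Anosov with respect to isotropic lines and planes, and its limit map is positive \cite{GLW}.
\end{enumerate}

Triples of maximal index turn out to be positive.

\begin{prop}\label{prop:triple}
Let $y,y'\in Y$ have base points $x<x'$, and suppose that $c(y_\infty,y,y')=\cmax$. Then $a(y)\ne a(y')$ and
\begin{equation}\label{eq:slope}
m(y)<\frac{b(y')-b(y)}{a(y')-a(y)}<m(y').
\end{equation}
The element $u=u(y)^{-1}u(y')$ lies in $U^{>0}$ if $a(y)<a(y')$, and in $\varepsilon U^{>0}\varepsilon$ otherwise. Conversely, in the orthogonal case, $u\in U^{>0}$ implies $c(y_\infty,y,y')=2$.
\begin{proof}
The flags are pairwise transverse by Proposition \ref{prop:bound}, so $u$ is defined. By \eqref{eq:law} we may assume that $y=F_0$ and $y'=uF_0$. Then \eqref{eq:slope} reads $0<b/a<m$.

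\emph{The linear case.} Lift the three lines to the angles $-\frac12$, $0$ and $t\in(-\frac12,\frac12)$, where $m=\tan\pi t$. Formula \eqref{eq:c} becomes $c=\iota(\wt h(t))$. If $c=\frac32$, then \eqref{eq:disp} gives
\[1<\wt h(t)<t+1.\]
So $t>0$, and $\wt h$ has no fixed point in $[t,1]$. In particular $\vec v\ne0$. By \eqref{eq:h} the line $\bR\vec v$ is invariant under $h$, and by \eqref{eq:disp} its lifts are fixed by $\wt h$. One of them therefore lies in $(0,t)$. This says that $a\ne0$ and $0<b/a<m$.

Since $\wt h(t)\in(1,\frac32)$, the second coordinate $m-b\beta_1/z$ of $h(1,m)$ is negative. If $a>0$, these inequalities and \eqref{eq:signs} show that all the minors \eqref{eq:minors} are positive. If $a<0$, the same holds for $\varepsilon u\varepsilon$.

\emph{The orthogonal case.} Formula \eqref{eq:c} becomes $c=j(\wt l_0,\wt h\,\wt l_{\vec m})$. As in Proposition \ref{prop:bound}, we choose $\Pi$ so that $\wt h$ preserves $t$. Then $\wt h$ is an involution preserving $j$. Put $\wt l=\sigma\wt h\,\wt l_0$, so that
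\[c=j(\wt l,\wt l_{\vec m})+1.\]
If $h$ fixes $\ell_0$, then $c=j(\wt l_0,\wt l_{\vec m})\le1$. Otherwise $\wt l_0$ and $\wt h\,\wt l_0$ are distinct points with the same $t$. Their lines are then not orthogonal, and $j(\wt l_0,\wt l)=1$.

Suppose that $c=2$. Then $j(\wt l_0,\wt l)=j(\wt l,\wt l_{\vec m})=1$, and the lines in each pair are not orthogonal. So $\wt l_0\ll\wt l\ll\wt l_{\vec m}$. Hence $\wt l=\wt l_{\vec v}$, where $\vec v$ and $\vec v'=\vec m-\vec v$ lie in $M^+$. Since the reflection $h$ takes $\bR\ell_0$ to $\bR\ell_{\vec v}$, we can write $\vec w=s\ell_0+s'\ell_{\vec v}$. The norm $\langle\vec w,\vec w\rangle=-ss'\langle\vec v,\vec v\rangle$ is negative, so $ss'>0$. Thus $u$ or $\varepsilon u\varepsilon$ has the form \eqref{eq:semigroup}, according to the sign of $a=s+s'$. Moreover $b/a=\frac{s'}{s+s'}\psi(\vec v)$ lies in $(0,m)$.

Conversely, if $u$ has the form \eqref{eq:semigroup}, then $h$ exchanges $\bR\ell_0$ and $\bR\ell_{\vec v}$. So $\wt l$ and $\wt l_{\vec v}$ lift the same line. Both have relative index $1$ from $\wt l_0$, so they are equal, and $c=2$.
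\end{proof}
\end{prop}

\begin{rmk}\label{rmk:maslov}
Suppose, in the linear case, that $u$ preserves the symplectic form used in \cite{BK}. Then $\beta=\det(\vec v,\cdot)$, so $\det(\eta,h\eta)=\beta(\eta)^2/z\ge0$ and $t\le\wt h(t)<t+1$. The Maslov form of the three Lagrangians is a positive multiple of $\left(\begin{smallmatrix}ab-z&b\\b&m\end{smallmatrix}\right)$. Its determinant $b\beta_1-mz$ is $-z$ times the second coordinate of $h(1,m)$. So $\wt h(t)$ lies in $(-1,0)$, $(0,1)$ or $(1,2)$ when the Maslov index $\mathcal M$ is $-1$, $0$ or $1$ respectively. Hence $c=\mathcal M+\frac12$ on transverse triples, and maximal index is the decreasing curvature condition of \cite{BK}.
\end{rmk}

\subsection{Positivity and limit curves}

A single triple cannot distinguish $U^{>0}$ from $\varepsilon U^{>0}\varepsilon$, but positivity of longer tuples requires the same choice for every pair. The continuity of the limit curve enforces this.

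\begin{lem}\label{lem:plane}
Let $a,b:\bR\to\bR$ be continuous, let $A\subset\bR$ be dense, and let $m:A\to\bR$. Suppose that for all $x<x'$ in $A$ we have $a(x)\ne a(x')$ and
\[m(x)<\frac{b(x')-b(x)}{a(x')-a(x)}<m(x').\]
Then $a$ is strictly monotone.
\begin{proof}
It suffices to show that $a$ is injective. Suppose that $a(x_0)=a(x_1)$ with $x_0<x_1$, and translate so that $a(x_0)=b(x_0)=0$. The function $m$ is increasing, so the slopes are bounded on bounded intervals. Passing to the limit gives $b(x_1)=0$.

Let $x\in A\cap(x_0,x_1)$ satisfy $a(x)\neq0$. The chord from $x_0$ to $x$ has slope at most $m(x)$, and the chord from $x$ to $x_1$ has slope at least $m(x)$. They are the same chord, so $b(x)=m(x)a(x)$.

Since $a$ is continuous, and injective on $A$, there are $x<x'$ in $A\cap(x_0,x_1)$ with $a(x)a(x')>0$. The slope $r$ of the chord between them satisfies
\[(m(x')-r)\,a(x')+(r-m(x))\,a(x)=0.\]
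Both coefficients are positive, which is a contradiction.
\end{proof}
\end{lem}

\begin{defn}
A subset $D\subset Y$ is \emph{maximal} if its base points are distinct and dense in $C$, and $c=\cmax$ on every triple in $D$ with positively oriented base points.
\end{defn}

\begin{prop}\label{prop:extend}
Let $D$ be maximal.
\begin{enumerate}
\item Every $y_\infty\in D$ has a chart in which $u(y)^{-1}u(y')\in U^{>0}$ for all $y,y'\in D\setminus\{y_\infty\}$ with base points $x<x'$.
\item For every $x\in C$, the flags of $D$ converge to a flag $F_D(x)\in Y_x$ as their base points tend to $x$ from the left. The map $F_D$ is positive.
\end{enumerate}
\begin{proof}
The coordinates $a,b$ depend only on the line $p_x$, so they are continuous functions on $C\setminus\{x_\infty\}$. By \eqref{eq:slope} and Lemma \ref{lem:plane}, $a$ is strictly monotone. After changing the chart by $\varepsilon$ we may assume that it is increasing. Proposition \ref{prop:triple} then gives (1).

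For (2), use such a chart with $x_\infty\ne x$. A flag of $Y$ in the chart is determined continuously by its base point and by the coordinate $m$, or $\vec m$ in the orthogonal case. Along $D$ this coordinate is increasing, for the order defined by $M^+$ in the orthogonal case. To the left of $x$ it is bounded above by its value at any later point. So it converges, and the limit $F_D(x)=u_xF_0$ exists.

If $x<x'$, choose $y,y'\in D$ whose base points lie in this order strictly between $x$ and $x'$. In the product
\[u_x^{-1}u_{x'}=\big(u_x^{-1}u(y)\big)\big(u(y)^{-1}u(y')\big)\big(u(y')^{-1}u_{x'}\big),\]
the middle factor lies in $U^{>0}$ and the other two lie in its closure. So $u_x^{-1}u_{x'}\in U^{>0}$. Any finite subset of $C$ avoids the base point of some $y_\infty\in D$, and therefore $F_D$ is positive.
\end{proof}
\end{prop}

\begin{prop}\label{prop:rigid}
If $|e(\rho)|=(2g-2)\,\cmax$, then there is a positive equivariant map $F$ on $C$ with $F(x)\in Y_x$ for all $x$.
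\begin{proof}
Normalize $\theta$ as in Corollary \ref{cor:MW}. Let $D$ and $D'$ be two independent sequences of independent random points of $Y$ with law $\nu_\zeta$. For $\gamma\in\Gamma$, the joint law of any three points of $D\cup\gamma D'$ is equivalent to $\nu_\zeta^{\otimes3}$. Since $\Gamma$ is countable, almost surely the sets $D$, $\gamma D'$ and $D\cup\gamma D'$ are maximal for every $\gamma$. Fix such a pair of sequences.

A maximal set and a maximal subset of it have the same left limits. So $F_D=F_{\gamma D'}$ for every $\gamma$, including $\gamma=1$. Hence
\[F_D(\gamma x)=F_{\gamma D'}(\gamma x)=\rho(\gamma)F_{D'}(x)=\rho(\gamma)F_D(x),\]
and we take $F=F_D$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Local constancy, the inequality and the realization of all values are Proposition \ref{prop:const}, Corollary \ref{cor:MW} and Proposition \ref{prop:values}. By (P1), a Hitchin representation is joined to an irreducible Fuchsian one through projective Anosov representations, so it has $|e|=3g-3$.

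Conversely, suppose that $|e(\rho)|=3g-3$. Then $\Lambda$ is non-contractible. By Proposition \ref{prop:rigid} and (P2), any four distinct lines $p_x$ are independent. The map $x\mapsto p_x$ is continuous and equivariant, so $\rho$ is Hitchin by (P1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}]
Local constancy and the inequality are again Proposition \ref{prop:const} and Corollary \ref{cor:MW}. If $|e(\rho)|=4g-4$, then $\rho$ is spacelike, and it is $\Theta$-positive by Proposition \ref{prop:rigid} and (P3).

Conversely, let $\rho$ be $\Theta$-positive, with continuous positive limit map $F$. The vector $s\ell_0+s'\ell_{\vec v}$ in \eqref{eq:semigroup} is negative. So, for generators of any three distinct lines $p_x$, the product of the three pairings is positive. When $q=3$, we choose the sign of the form so that this holds. It follows that the $p_x$ have continuous generators $\vec p_x$ with positive pairings, and that their rays are unique up to one global sign.

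The index $c$ can now be defined, since its construction does not use the group action. By the last part of Proposition \ref{prop:triple}, applied with $\theta$ or with $-\theta$, we have $c=\pm2$ on triples of flags $F(x)$. The index is locally constant on transverse triples, so the sign is the same for all positively oriented triples.

Suppose that some $\rho(\gamma)$ reversed the sign of the generators. Then $-\rho(\gamma)$ would preserve $\Omega$ and the oriented curve $F$, and would reverse the orientation of positive $3$-planes. It would change the sign of the class of $\theta$, and hence of $c$, which is impossible. So $\rho$ is spacelike. Proposition \ref{prop:integral}, with $\mu_x$ the Dirac mass at $F(x)$, gives $|e(\rho)|=4g-4$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:components}]
A path of representations into $\PSL(4,\bR)$ lifts to $\SL(4,\bR)$ if its starting point does. By \eqref{eq:double}, the Euler number does not depend on the lift. So the $6g-5$ values in Theorem \ref{thm:main} occur on distinct components. There are $4g-6$ values with $g\le|e|\le3g-4$. It remains to show that a reducible $\rho$ with non-contractible limit curve has $|e(\rho)|\le g-1$.

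The semisimplification of $\rho$ is projective Anosov \cite[Proposition 1.8]{GGKW} and is a limit of $\SL(4,\bR)$-conjugates of $\rho$. It therefore has the same Euler number. So we may assume that $\V=\V_1\oplus\V_2$ is a nontrivial invariant splitting. Attracting lines lie in $\V_1$ or $\V_2$, and they are dense in the connected set $\Lambda$. Hence we may assume that $\Lambda\subset\Proj(\V_1)$.

If $\dim\V_1=3$, then after multiplying $\rho$ by a sign character it fixes a ray of $\V_2$. This is a fixed point in $X$, so $e(\rho)=0$. If $\dim\V_1=2$, then $\Lambda=\Proj(\V_1)$ and both summands have invariant orientations. By Lemma \ref{lem:split}, $\pm e(\rho)$ is the Euler number of the flat plane bundle $\V_2$. This is at most $g-1$ in absolute value by \cite{Mil}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:split}]
The covering $\wedge^2:\SL(4,\bR)\to\SO_0(3,3)$ takes the Anosov condition for $2$-planes to the projective Anosov condition. For $q=3$, $\Theta$-positivity is Lusztig's positivity. The first statement therefore follows from Theorem \ref{thm:orth}, (P2) and (P3).

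A Hitchin representation into $\G_2$ deforms through Anosov representations to $\mathrm{Sym}^6\rho_0$. The invariant form $\langle\xi^6,\eta^6\rangle=\det(\xi,\eta)^6$ is positive on the rotation weights $0,\pm4$ and negative on the weights $\pm2,\pm6$. So this representation is spacelike, and the plane $\mathcal N_\zeta$ in \eqref{eq:normal} has weight $4$. This gives $|e|=4g-4$.

Conversely, let $\rho:\Gamma\to\G_2$ have $|e(\rho)|=4g-4$. It is $\Theta$-positive in $\SO_0(3,4)$, and we saw above that the image of its limit map $F$ is a maximal set for one of the signs of $\theta$. The full flag manifold of $\G_2$ is a closed orbit in the space of flags formed by an isotropic line and plane, and it has the same transversality relation. It contains the attracting flags of the $\rho(\gamma)$, and hence the curve $F$.

Take a chart as in Proposition \ref{prop:extend}(1), with $F_0$ on the curve. Write $F(x)=v(x)F_0$, where $v(x)$ lies in the maximal unipotent subgroup of $\G_2$ fixing $y_\infty$. We parametrize the curve by the continuous increasing function $a+m$. For an increment of this function of size $r$, the parameters $s,s',\vec v,\vec v'$ in \eqref{eq:semigroup} are $O(r)$. So the curve is locally Lipschitz. Moreover $s\ell_0+s'\ell_{\vec v}=(s+s')\vec f_0+O(r^2)$, so to first order the line of $F$ moves inside the plane of $F$.

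Consider how the six root vectors of this unipotent subgroup move $F_0$. The short simple one, $X_1$, moves the line inside the plane and fixes the plane. The long simple one, $X_2$, fixes the line and moves the plane in an isotropic direction of $M$. The other four move the line in directions which are independent modulo the plane. Hence
\[v^{-1}\dot v=A_1X_1+A_2X_2\]
almost everywhere, for some real functions $A_1,A_2$. Here $\dot a$ is $A_1$ times a continuous nonzero function, and $\dot{\vec m}$ is $A_2$ times a continuous nonzero isotropic vector. Since $\dot a\ge0$ and $\dot{\vec m}\in\overline{M^+}$, each $A_i$ has constant sign. We choose the signs of the $X_i$ so that $A_1,A_2\ge0$.

For $x<x'$, the element $v(x)^{-1}v(x')$ then lies in Lusztig's closed semigroup of nonnegative elements. By transversality it lies in the open Bruhat cell, so it is totally positive \cite{Lus}. Thus $F$ is a positive curve for $\G_2$, and $\rho$ is Hitchin by (P2).
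\end{proof}

\end{document}
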